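\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}

\newcommand{\G}{\Gamma}
\newcommand{\e}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\mC}{{\mathbb C}}
\newcommand{\mN}{{\mathbb N}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\mS}{{\mathbb S}}
\newcommand{\mT}{{\mathbb T}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fE}{{\mathfrak E}}
\newcommand{\wtW}{{\widetilde W}}
\newcommand{\ch}{{\rm ch}}

\begin{document}

\begin{abstract}
We determine when the crossed product of a compact metrizable space by an action of $\mZ^d$, or of any countable abelian group, embeds in an AF algebra. This happens exactly when the crossed product is stably finite, and exactly when the branched manifolds obtained by coding the orbits all carry positive weights. The case $d=1$ is a theorem of Pimsner, and the case $d\geq 2$ answers a question of Voiculescu. The embedding is built from a field of projections which respects the codes, and which is extended one simplex at a time with vanishing Chern integrals. The action need not be free or minimal, and need not preserve a measure of full support. For zero-dimensional spaces, the result also holds for polycyclic and locally nilpotent groups.
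\end{abstract}

\title{AF embeddings of crossed products and branched manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}\label{sec-intro}

This work concerns the crossed product $C(X)\rtimes\G$, where $\G$ is a countable amenable group acting on a compact metrizable space $X$. We ask when it embeds in an \emph{AF algebra}, that is, in an inductive limit of finite-dimensional $C^*$-algebras. An algebra with such an embedding is quasidiagonal, and a quasidiagonal algebra is stably finite. Blackadar and Kirchberg \cite{BK} asked whether these implications can be reversed for separable nuclear algebras.

The model for our results is the theorem of Pimsner \cite{Pimsner} for $\G=\mZ$. It states that the three properties are equivalent for $C(X)\rtimes\mZ$, and that they hold exactly when every point of $X$ is chain recurrent. Voiculescu \cite{Voiculescu} posed the problem of deciding AF embeddability for several commuting homeomorphisms; see also \cite{BO}. In Pimsner's proof, closed pseudo-orbits supply finite-dimensional approximations. These are not available in higher rank, as a subshift of finite type over $\mZ^2$ may have no periodic points.

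Matui \cite{Matui2002} obtained AF embeddings for certain minimal actions of $\mZ^2$ on the Cantor set. Lin \cite{Lin} proved that $C(X)\rtimes\mZ^d$ embeds in a unital \emph{simple} AF algebra if and only if $X$ has an invariant probability measure of full support. Schafhauser \cite{Schafhauser} extended this to all amenable groups, following the quasidiagonality theorem of Tikuisis, White and Winter \cite{TWW}. These results require a faithful trace, while Gabe \cite{Gabe} treats algebras with no traces at all. For zero-dimensional $X$, a condition on coboundaries governs finiteness for actions of $\mZ$ and of free groups, as in the works of Brown \cite{Brown}, Kerr and Nowak \cite{KN}, and Rainone \cite{Rainone}. To our knowledge, without a measure of full support the problem was open already for $\mZ^2$ acting on the Cantor set.

A classical example shows that a new condition is needed. Compactify $\mZ^2$ by its circle of directions. Each translation acts chain recurrently on the resulting space. However, the crossed product is the algebra of pseudodifferential operators of order zero on the $2$-torus, which is not stably finite because there are elliptic systems of non-zero index.

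The condition we find is stated in terms of codes. Let $\cS=\{S_i\mid i\in\cI\}$ be a finite closed cover of $X$, and let $F\subset\G$ be finite. A \emph{code on $F$} is a map $u\colon F\to\cI$ for which some $x\in X$ satisfies $\gamma x\in S_{u(\gamma)}$ for all $\gamma\in F$. A \emph{weight} assigns a real number to each code on $F$. It is \emph{balanced} if, whenever $E$ and a translate $Eg$ both lie in $F$, the total weight of the codes showing a given pattern on $E$ equals the total weight of those showing the translated pattern on $Eg$. When $\G=\mZ^d$ and $F$ is a cube, the codes are the top cells of a branched $d$-manifold, and the balanced weights are its real $d$-cycles.

Our main result is the following.

\begin{thm}\label{thm-main1}
Let a countable abelian group $\G$, for example $\mZ^d$, act on a compact metrizable space $X$. Then the following are equivalent:
\begin{enumerate}
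\item $C(X)\rtimes\G$ embeds in an AF algebra;
\item $C(X)\rtimes\G$ is quasidiagonal;
\item $C(X)\rtimes\G$ is stably finite;
\item for every finite closed cover of $X$ and every finite $F\subset\G$, the codes on $F$ admit a strictly positive balanced weight.
\end{enumerate}
\end{thm}

For $\G=\mZ$ the branched manifolds are directed graphs, and (4) says that every edge lies on a directed circuit. This is Pimsner's condition. In general, the weights for different $F$ need not be compatible, so they need not come from a measure on $X$.

The construction of the embedding works for a larger class of groups, which we call \emph{locally finite dimensional}. It is defined in Section~\ref{sec-coordinates}, and contains every countable group whose finitely generated subgroups are virtually polycyclic. A \emph{positive coboundary} is a non-zero, non-negative function which is a finite sum of terms $g-\gamma g$, with $g\in C(X,\mZ)$ and $\gamma\in\G$.

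\begin{thm}\label{thm-main2}
Let a locally finite dimensional group $\G$ act on a compact metrizable space $X$. Then {\rm (4)} implies {\rm (1)}. If $X$ is zero-dimensional, then each of {\rm (1)}, {\rm (2)} and {\rm (3)} holds if and only if $X$ has no positive coboundary.
\end{thm}

We do not know whether Theorem~\ref{thm-main2} holds for all amenable groups, as the constants in our construction depend on a dimension in an uncontrolled way.

Our use of codes and branched manifolds follows the work of Clark, Hurder and Lukina \cite{CHL} on the shape of matchbox manifolds. They code the orbits at a nested sequence of scales, introduce barycentric coordinates along the leaves which are stable where the code is constant, and collapse the transverse Cantor sets to obtain a tower of branched manifolds. For tiling spaces such towers go back to Anderson and Putnam \cite{AP} and to G\"ahler and Sadun \cite{Sadun}, and positive weights on them were studied in \cite{BBG}. The theorem of \cite{CHL} concerns minimal spaces, for which our question is already settled. To construct the embedding, we attach to each simplex the part of the code shared by its vertices, and we extend over the simplices a field of projections which commutes with these codes. The new point is that this can be done with a Lipschitz constant independent of the number of codes and of their weights. The obstructions are removed by making every Chern integral vanish.

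The rest of the paper is arranged as follows. Section~\ref{sec-codes} relates weights to coboundaries, and passes to the inverse limit of the codings. Section~\ref{sec-cohomology} transfers a positive coboundary from a coding to the $K$-theory of an ideal in the crossed product, and Section~\ref{sec-finite} deduces that (3) implies (4). Section~\ref{sec-coordinates} introduces simplicial coordinates on the orbits, and Section~\ref{sec-extension} solves the extension problem on one simplex. The field of projections is constructed in Section~\ref{sec-field}, and Section~\ref{sec-embedding} obtains the embedding from it by passing from each scale to the next.

Several ingredients have precedents. The use of a totally ordered $K_0$-group is due to Spielberg \cite{Spielberg}, and appears also in \cite{Brown}. Almost equivariant maps to simplicial complexes are taken from Guentner, Willett and Yu \cite{GWY}. Lipschitz homotopies combined with Rokhlin towers are a standard tool for group actions on $C^*$-algebras, as in \cite{Matui2011}. Lemma~\ref{lem-uniform} is in the spirit of the Lipschitz control of $K$-theory in \cite{WXY}.

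\section{Codes and branched manifolds}\label{sec-codes}

In this section, we express condition (4) in terms of coboundaries. Throughout the paper $\G$ is countable and amenable, so full and reduced crossed products agree and are nuclear. The group acts on functions by $(\gamma f)(x)=f(\gamma^{-1}x)$.

\subsection{Itineraries}

Let $\cS=\{S_i\mid i\in\cI\}$ be a finite closed cover of $X$. An \emph{itinerary} of $x\in X$ is a map $w\colon\G\to\cI$ with $\gamma x\in S_{w(\gamma)}$ for all $\gamma$. Its values at different elements of $\G$ may be chosen independently. Let $\G$ act on $\cI^{\G}$ by $(gw)(\gamma)=w(\gamma g)$, and set
$$Z_{\cS}=\{(x,w)\in X\times\cI^{\G}\mid w \text{ is an itinerary of } x\}.$$
This is a compact $\G$-space, and the projection $q\colon Z_{\cS}\to X$ is onto. The image of $Z_{\cS}$ in $\cI^{\G}$ is a subshift $\Sigma_{\cS}$. The codes on $F$ are the restrictions to $F$ of the points of $\Sigma_{\cS}$.

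For $\G=\mZ^d$ and $n\geq1$, the codes form a cubical complex. A cell in the directions $P\subset\{1,\dots,d\}$ is a code on the box with $n+1$ sites in each direction of $P$ and $n$ sites in the others. Its faces are found by deleting a first or last layer. This is the branched manifold of Section~\ref{sec-intro}.

\subsection{Weights and coboundaries}

\begin{lemma}\label{lem-weights}
The subshift $\Sigma_{\cS}$ has no positive coboundary if and only if, for every finite $F\subset\G$, the codes on $F$ admit a strictly positive balanced weight.
\end{lemma}
\proof
View functions of the code on $F$ as functions on $\Sigma_{\cS}$. Let $V_F$ be the rational span of the differences between the indicator function of a pattern on $E$ and that of its translate on $Eg$, where $E,Eg\subset F$. Each element of $V_F$ is a rational multiple of a coboundary, and each coboundary lies in $V_F$ for $F$ large. A weight is balanced exactly when it is orthogonal to $V_F$. By Stiemke's theorem of the alternative, there is a strictly positive vector orthogonal to $V_F$ if and only if $V_F$ contains no non-zero non-negative vector.
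\endproof

\begin{prop}\label{prop-invlim}
If {\rm (4)} holds, then $X$ is a factor of a zero-dimensional compact metrizable $\G$-space with no positive coboundary.
\end{prop}
\proof
Choose finite closed covers $\cS_n$ with mesh tending to zero, such that $\cS_{n+1}$ consists of the intersections of the members of $\cS_n$ with those of some other closed cover. Forgetting the second index gives surjections $\Sigma_{\cS_{n+1}}\to\Sigma_{\cS_n}$. Let $Z$ be the inverse limit. For a point $(w_n)$ of $Z$, the members of $\cS_n$ named by $w_n$ at the identity of $\G$ decrease to a single point of $X$. This defines a continuous equivariant surjection $Z\to X$. Any finitely many functions in $C(Z,\mZ)$ factor through one $\Sigma_{\cS_n}$, so $Z$ has no positive coboundary by Lemma~\ref{lem-weights}.
\endproof

\section{Cohomology of itinerary spaces}\label{sec-cohomology}

In this section $\G=\mZ^d$ with $d\geq1$. We show that a positive coboundary on $\Sigma_{\cS}$ comes from a $K$-theory class over $X$, although $X$ may have no non-trivial clopen sets. For a locally compact $\G$-space $W$, let $\Omega(W)=(W\times\mR^d)/\G$ be the suspension. Cohomology means sheaf cohomology, with coefficients in $\mQ$ unless others are shown.

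\begin{lemma}\label{lem-onto}
The map $q^*\colon H^{d-1}(\Omega(X))\to H^{d-1}(\Omega(Z_{\cS}))$ is onto.
\end{lemma}
\proof
An equivariant sheaf $\cG$ on $X$ pulls back to $X\times\mR^d$ and descends to a sheaf $\cG^{\Omega}$ on $\Omega(X)$. Take $\cG=q_*\mQ$. As $q$ is proper with totally disconnected fibers, we have $H^*(\Omega(Z_{\cS}))=H^*(\Omega(X);\cG^{\Omega})$. It thus suffices to show that $H^i(\Omega(X);(\cG/\mQ)^{\Omega})=0$ for $i<d$.

Let $\cL_{\gamma}$ be the direct sum over $i\in\cI$ of the constant sheaves on the closed sets $\gamma^{-1}S_i$. Since $\cS$ is a cover, $\mQ$ embeds diagonally in $\cL_{\gamma}$. Then $\cG$ is the increasing union of the sheaves $\bigotimes_{\gamma\in F}\cL_{\gamma}$, for $F\subset\G$ finite. Let $\cG_k$ be the sum of those with $|F|\leq k$. Then $\cG_0=\mQ$, and one checks on stalks that for $k\geq1$,
$$\cG_k/\cG_{k-1}=\bigoplus_{|F|=k}\cN_F,\qquad \cN_F=\bigotimes_{\gamma\in F}(\cL_{\gamma}/\mQ).$$
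The group $\mZ^d$ permutes its non-empty finite subsets freely. Hence $(\cG_k/\cG_{k-1})^{\Omega}$ is a direct sum of sheaves $\rho_!\,{\rm pr}^*\cN_F$, one for each orbit, where $\rho\colon X\times\mR^d\to\Omega(X)$ is the covering map and ${\rm pr}$ is the projection to $X$. For these,
$$H^i(\Omega(X);\rho_!\,{\rm pr}^*\cN_F)=H^i_c(X\times\mR^d;{\rm pr}^*\cN_F)=H^{i-d}(X;\cN_F),$$
which is zero for $i<d$. Cohomology on a compact space commutes with direct sums and increasing unions, so the claim follows by induction on $k$.
\endproof

For $W$ second countable, Green's imprimitivity theorem \cite{Green}, Connes' Thom isomorphism \cite{Connes} and the Chern character combine to give an isomorphism
\begin{equation}\label{eq-chern}
\ch\colon K_0(C_0(W)\rtimes\G)\otimes\mQ\longrightarrow\bigoplus_{i\,\equiv\, d\ ({\rm mod}\ 2)}H^i_c(\Omega(W)).
\end{equation}
It is natural for proper equivariant maps, and for inclusions of open invariant subsets.

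\begin{lemma}\label{lem-pure}
If $V\subset W$ is compact and open, then $\ch[1_V]$ lies in $H^d_c(\Omega(W))$.
\end{lemma}
\proof
The map $x\mapsto(1_V(\gamma x))_{\gamma}$ is proper and equivariant from the open set $\G V$ to $W'=\{0,1\}^{\G}\setminus\{0\}$, and $1_V$ is the pull-back of a coordinate function. By naturality, it suffices to show that $H^i_c(\Omega(W'))=H^i(\G;C_c(W',\mQ))$ vanishes for $i\neq d$, where $C_c(W',\mQ)$ denotes the locally constant functions with compact support. The non-empty products of distinct coordinate functions form a basis of this module, and $\G$ permutes them freely. A free $\mQ[\mZ^d]$-module has cohomology only in degree $d$.
\endproof

\begin{prop}\label{prop-transfer}
Let $\Phi$ be a positive coboundary on $\Sigma_{\cS}$, viewed as a function on $Z_{\cS}$. Set $\wtW=\G\cdot\{\Phi>0\}$ and $W=q(\wtW)$. Then $W$ is open and $\wtW=q^{-1}(W)$. Moreover, there are $m\geq1$ and a class $y\in K_0(C_0(W)\rtimes\G)$ which maps to zero in $K_0(C(X)\rtimes\G)$, and which satisfies $q^*y=m[\Phi]$ in $K_0(C_0(\wtW)\rtimes\G)$.
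\end{prop}
\proof
Let $w,w'\in\Sigma_{\cS}$ differ at finitely many sites. For $g\in C(\Sigma_{\cS},\mZ)$, the function $\gamma\mapsto g(\gamma w')-g(\gamma w)$ has finite support, and its sum is unchanged when $g$ is translated. Therefore
\begin{equation}\label{eq-telescope}
\sum_{\gamma\in\G}\left(\Phi(\gamma w')-\Phi(\gamma w)\right)=0.
\end{equation}
Suppose that $\Phi$ vanishes on the orbit of one itinerary $w$ of $x$, but not on the orbit of another. Copying finitely many values of the second into $w$ gives an itinerary $w'$ of $x$ for which the sum \eqref{eq-telescope} is positive. This is impossible, so $\wtW=q^{-1}(W)$. As $q$ is a closed surjection, $W$ is open.

Set $X_0=X\setminus W$ and $Z_0=q^{-1}(X_0)$. The class $[\Phi]=\sum_{j\geq1}[1_{\{\Phi\geq j\}}]$ maps to zero in $K_0(C(Z_{\cS})\rtimes\G)$, since $\Phi$ is a coboundary. By Lemma~\ref{lem-pure}, $\ch[\Phi]$ has degree $d$. The exact sequence
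$$H^{d-1}(\Omega(Z_0))\stackrel{\delta}{\longrightarrow}H^d_c(\Omega(\wtW))\longrightarrow H^d(\Omega(Z_{\cS}))$$
then gives $\ch[\Phi]=\delta\eta$ for some $\eta$. Now $Z_0$ is the itinerary space of $X_0$ for the restricted cover, so $\eta=q^*\eta_0$ by Lemma~\ref{lem-onto}. The class $\delta\eta_0\in H^d_c(\Omega(W))$ maps to zero in $H^d(\Omega(X))$, and pulls back to $\ch[\Phi]$. A suitable positive multiple of $\ch^{-1}(\delta\eta_0)$ is the image of a class $y$ with the required properties.
\endproof

\section{Stable finiteness and positive weights}\label{sec-finite}

In this section, we prove that (3) implies (4). A \emph{trace} on a $C^*$-algebra $J$ will here mean a lower semicontinuous trace $J_+\to[0,\infty]$, extended to matrices without normalization. Set $d_{\tau}(c)=\lim_n\tau(c^{1/n})$. A densely finite trace is finite on the Pedersen ideal, and induces $\tau_*\colon K_0(J)\to\mR$. We write $\precsim$ for Cuntz subequivalence, and $\cQ$ for the universal UHF algebra.

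We use the following form of strict comparison \cite{Rordam,ERS}, which incorporates the theorem that quasitraces on exact algebras are traces \cite{Haagerup}. Let $J$ be exact, and let $c,c'$ be positive matrices over $J$. If there is $\kappa<1$ with $d_{\tau}(c)\leq\kappa\, d_{\tau}(c')$ for all traces $\tau$, then $c\precsim c'$ over $J\otimes\cQ$.

\begin{lemma}\label{lem-comparison}
Let $J$ be a non-zero closed ideal in a separable unital nuclear $C^*$-algebra $A$. Let $f$ be a positive contraction in the Pedersen ideal of $J$, such that $(f-t)_+$ is full in $J$ for all $0\leq t<1$. Suppose that $y\in K_0(J)$ maps to zero in $K_0(A)$, and that there is an integer $C\geq1$ with $d_{\tau}(f)\leq C\,\tau_*(y)$ for every densely finite trace $\tau$ on $J$. Then $A$ is not stably finite.
\end{lemma}
\proof
The class $y$ is the index of a unitary matrix over $A/J$. Lift it to a contraction $x_0$, and set
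$$x=x_0\,h(x_0^*x_0)\oplus(1-f)^{1/2}\in M_n(A),\qquad h(t)=\min\{\sqrt2,t^{-1/2}\}.$$
Then $a=1-x^*x=(1-2x_0^*x_0)_+\oplus f$ and $b=1-xx^*=(1-2x_0x_0^*)_+\oplus f$ lie in the Pedersen ideal of $M_n(J)$. As $f$ is full, there is $M\geq1$ with $a,b\precsim f^{\oplus M}$. Write $a_t=(a-t)_+$ and $b_t=(b-t)_+$, and note that $a_t$ is full for $t<1$.

Let $\tau$ be densely finite, and set $s=\tau_*(y)$. The usual formula for the index map gives $s=\tau(a)-\tau(b)$. The spectral measures of $a$ and $b$ with respect to $\tau$ are finite on $(0,1]$, and they agree on $(0,1)$ by the trace property. Hence
$$d_{\tau}(a_t)-d_{\tau}(b_t)=s\quad\text{for } 0\leq t<1.$$
Set $N=(M+1)C+1$ and $t_j=j/(N+1)$, and define
$$c=f\oplus\bigoplus_{j=1}^{N}b_{t_{j-1}},\qquad c'=\bigoplus_{j=1}^{N}a_{t_j}.$$
Then $d_{\tau}(c')-d_{\tau}(c)\geq Ns-d_{\tau}(b)-d_{\tau}(f)\geq s$, while $d_{\tau}(c')\leq NMCs$. So $d_{\tau}(c)\leq\kappa\,d_{\tau}(c')$ with $\kappa=1-1/(NMC)$. If $\tau$ is not densely finite, then $d_{\tau}(c')=\infty$ since $c'$ is full. It follows that $c\precsim c'$ over $J\otimes\cQ$.

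The elements $e_j=(t_j-b)_+$ and $e_j'=(t_j-a)_+$ are Cuntz equivalent, being the same cut-down of $xx^*$ and $x^*x$. Also, $e_j+b_{t_{j-1}}$ is invertible and $e_j'$ is orthogonal to $a_{t_j}$. Thus, in the Cuntz semigroup of $A\otimes\cQ$,
$$N[1_n]+[f]\leq\sum_j[e_j]+[c]\leq\sum_j[e'_j]+[c']\leq N[1_n].$$
As $f\neq0$, the projection $1_{Nn}$ is infinite \cite[Lemma~3.1]{KR}. Since $A\otimes\cQ$ is an inductive limit of matrix algebras over $A$, the algebra $A$ is not stably finite.
\endproof

\begin{thm}\label{thm-necessary}
If $\G$ is abelian and $C(X)\rtimes\G$ is stably finite, then {\rm (4)} holds.
\end{thm}
\proof
Suppose that (4) fails, so that some $\Sigma_{\cS}$ has a positive coboundary $\Phi$.

\emph{Step 1. Reduction to $\mZ^d$.} The expression for $\Phi$ involves finitely many group elements and sites, so we may replace $\G$ by a finitely generated subgroup $\mZ^d\times T$, with $T$ finite. The function $\sum_{t\in T}t\Phi$ is a positive coboundary for $\mZ^d$, and in particular $d\geq1$. As a $\mZ^d$-space, $\Sigma_{\cS}$ is the subshift of itineraries for the cover by the sets $\bigcap_{t\in T}t^{-1}S_{i(t)}$. Stable finiteness passes to subalgebras, so we may assume that $\G=\mZ^d$.

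\emph{Step 2. Evaluation of traces.} Take $W$, $\wtW$, $m$ and $y$ from Proposition~\ref{prop-transfer}, and set $J=C_0(W)\rtimes\G$. A densely finite trace $\tau$ on $J$ restricts to an invariant Radon measure $\mu$ on $W$. The dual group $\mT^d$ is connected, so it acts trivially on $K_0(J)$. Averaging $\tau$ over the dual action therefore does not change $\tau_*$. The average is the trace given by $\mu$ and the conditional expectation onto $C_0(W)$.

Order the set $\cI$, and assign to $x$ the itinerary which takes the least possible value at each site. This is an equivariant Borel section of $q$. It lifts $\mu$ to an invariant Radon measure $\widetilde\mu$ on $\wtW$, and the corresponding trace on $C_0(\wtW)\rtimes\G$ extends the averaged trace. As $q^*y=m[\Phi]$, we obtain
$$\tau_*(y)=m\int\Phi\,d\widetilde\mu\geq\widetilde\mu(\{\Phi>0\}).$$

\emph{Step 3. Comparison.} The translates of the compact set $q(\{\Phi>0\})$ cover $W$. Choose $f\in C_c(W)$ with $0\leq f\leq1$ which equals $1$ on this set, so that $(f-t)_+$ is full in $J$ for $t<1$. The compact set $q^{-1}({\rm supp}\,f)\subset\wtW$ is covered by a finite number $C$ of translates of $\{\Phi>0\}$. Hence $d_{\tau}(f)\leq C\,\tau_*(y)$ for every densely finite $\tau$. By Lemma~\ref{lem-comparison}, $C(X)\rtimes\G$ is not stably finite.
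\endproof

\section{Simplicial coordinates on the orbits}\label{sec-coordinates}

We now turn to the construction of embeddings. In this section, we introduce barycentric coordinates which vary slowly along the orbits of an auxiliary action.

Let $\fE$ be the simplicial complex with vertex set $\G\times\mN$, where $j$ is called the \emph{color} of the vertex $(\gamma,j)$. Its simplices are the finite non-empty sets of vertices with distinct colors. The group $\G$ acts by left translation, and permutes the simplices freely. A point of $\fE$ is a probability vector supported on a simplex, and distances are measured in the $\ell^1$-norm.

\begin{lemma}\label{lem-lipschitz}
Let $p$ be a projection-valued map on a subcomplex of $\fE$, which is $L$-Lipschitz on each simplex, with $L\geq1$. Then $p$ is $2L$-Lipschitz.
\end{lemma}
\proof
If $\xi,\xi'$ have disjoint supports, then $\|\xi-\xi'\|=2$ and there is nothing to prove. Otherwise, let $\eta$ be their coordinatewise minimum, normalized to have sum $1$. It shares a simplex with each of $\xi$ and $\xi'$, and lies within $\|\xi-\xi'\|$ of both.
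\endproof

Recall from \cite{GWY} that an action of a group $\Lambda$ on a compact space $Y$ has \emph{dynamic asymptotic dimension} at most $d$ if, for each finite $K\subset\Lambda$, there is an open cover $U_0,\dots,U_d$ of $Y$ with the following property. For each $i$, only finitely many elements of $\Lambda$ are products $g_r\cdots g_1$ of elements of $K$ such that $y,\,g_1y,\,\dots,\,g_r\cdots g_1y$ all lie in $U_i$ for some $y$.

\begin{defn}\label{def-lfd}
A countable amenable group is \emph{locally finite dimensional} if it has a free minimal action on a zero-dimensional compact metrizable space $Y$, whose restriction to each finitely generated subgroup has finite dynamic asymptotic dimension.
\end{defn}

Every countable group has a free minimal action on such a space \cite{HM}. Every free action of a virtually polycyclic group on such a space has finite dynamic asymptotic dimension \cite{CJMST}. So the class contains all countable groups whose finitely generated subgroups are virtually polycyclic, and in particular all countable abelian groups.

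\begin{prop}\label{prop-coordinates}
Let $\G$ and $Y$ be as in Definition~\ref{def-lfd}. For each finite $S\subset\G$ there is $d\geq0$ such that, for all $\e>0$, there is a locally constant map $\vp\colon Y\to\fE$, using any prescribed set of $d+1$ colors, with
$$\|\vp(sy)-s\vp(y)\|\leq\e\quad\text{for all } s\in S,\ y\in Y.$$
\end{prop}
\proof
We may assume that $S$ is symmetric and contains the identity. Let $d$ bound the dimension of the action of the subgroup it generates. Given $m\geq1$, take a cover $U_0,\dots,U_d$ as above for $K=S^{2m+1}$, and shrink it to a clopen cover. The $K$-steps inside $U_i$ generate an equivalence relation, which is implemented by a finite set of group elements. By freeness, there is an ordered finite clopen partition of $Y$ which separates the points of each class. Take as the base point of a class its member in the earliest piece.

For $y\in S^mU_i$, the set $S^my$ meets exactly one class. Define $c_i(y)\in\G$ by requiring that $c_i(y)^{-1}y$ be the base point of this class. Then $c_i$ is locally constant, and $c_i(sy)=s\,c_i(y)$ if $s\in S$ and both $y$ and $sy$ lie in $S^mU_i$. Let $a_i(y)=\max\{0,1-r/m\}$, where $r\leq\infty$ is least with $y\in S^rU_i$. Give the vertex $(c_i(y),i)$ the mass $a_i(y)$, and divide by $\sum_ia_i(y)\geq1$ to obtain $\vp(y)$. Then $\|\vp(sy)-s\vp(y)\|\leq2(d+1)/m$.
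\endproof

For $\mZ^d$ these maps can be written down directly. Let $Y$ be the dyadic odometer, so that each $y\in Y$ determines a cubical grid of side $2^n$ in $\mR^d$. Then $\vp(y)$ records the coordinates of the origin in the barycentric subdivision of this grid.

\section{Extensions over simplices}\label{sec-extension}

In this section, we extend a projection-valued map from the boundary of a simplex to its interior. The Lipschitz constant must not depend on the rank of the projections.

\subsection{Uniform trivializations}

\begin{lemma}\label{lem-uniform}
Given $k\geq0$, $N\geq1$ and $L>0$, there are $n$ and $L_*$ with the following property, for all $r\geq1$. Let $p\colon\mS^k\to M_N(M_r(\mC))$ be an $L$-Lipschitz projection-valued map with $[p]=[1]$ in $K_0(C(\mS^k,M_r(\mC)))$. Then there is an $L_*$-Lipschitz map $v$ from $\mS^k$ to the $N\times1$ matrices over $M_r(\mC)\otimes M_n(\mC)$, with $v^*v=1$ and $vv^*=p\otimes1_n$.
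\end{lemma}
\proof
If not, then for each $i$ there is a map $p_i$, for some $r_i$, which violates the conclusion with $n=i!$ and $L_*=i$. Set $E=\prod_iM_{r_i}(\mC)$. As the $p_i$ have a common Lipschitz constant, they define a projection $p\in M_N(C(\mS^k,E))$.

Every unitary matrix over $E$ is an exponential, so $K_1(E)=0$. Two projections over $E$ with the same rank in each coordinate are equivalent, so $K_0(E)\to\prod_iK_0(M_{r_i}(\mC))$ is injective. The natural splitting $K_0(C(\mS^k,E))=K_0(E)\oplus K_k(E)$ now shows that $[p]=[1]$.

We calculate in the monoid of equivalence classes of projections over $C(\mS^k,E)$. There is $m$ with $p+m\cdot1=(m+1)\cdot1$. Each value of $p$ is equivalent to $1$, so $p$ is full, and $m\cdot1$ is a summand of $m'p$ for some $m'$. Thus $p+m'p=1+m'p$. Using the two relations repeatedly gives
$$(m+m')\,p=m\cdot1+m'p=(m+m')\cdot1.$$
So for $n=m+m'$ there is a continuous $v$ with $v^*v=1$ and $vv^*=P$, where $P=p\otimes1_n$. Choose a Lipschitz map $\tilde v$ within $1/4$ of $v$. Then $P\tilde v(\tilde v^*P\tilde v)^{-1/2}$ is Lipschitz and isometric, and its range is $P$ by a comparison of ranks. For large $i$ the integer $n$ divides $i!$, and the $i$-th coordinate of this map contradicts the choice of $p_i$.
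\endproof

\subsection{Chern integrals}

A $*$-algebra is \emph{ultramatricial} if it is the union of an increasing sequence of finite-dimensional $C^*$-algebras. It carries a $C^*$-norm, and its completion is AF.

\begin{defn}
A \emph{scalar algebra} is a unital ultramatricial algebra $D$ with a tracial state $\tau$ which induces an order isomorphism of $K_0(D)$ onto a $\mQ$-subspace of $\mR$.
\end{defn}

By \cite{EHS,Elliott}, every countable $\mQ$-subspace of $\mR$ containing $1$ arises in this way, and an inclusion of subspaces is induced by a unital, trace-preserving embedding. A matrix algebra over $D$, with its normalized trace, is a scalar algebra with the same subspace. Projections with equal traces are equivalent. As $K_0(D)$ is divisible, the commutant of a finite-dimensional unital subalgebra of $D$ contains a unital copy of $M_n(\mC)$, for every $n$.

A \emph{field} in $M_N(D)$ is a Lipschitz projection-valued map whose values lie in one finite-dimensional subalgebra. We extend $\tau$ to $M_N(D)$ without normalization. For $k=2j>0$, a field $p$ has the real Chern form
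$$\ch_k(p)=\frac{1}{j!}\left(\frac{\sqrt{-1}}{2\pi}\right)^{j}\tau\left(p\,(dp)^k\right),$$
defined almost everywhere. If $p$ is defined on $\mS^k$, then by Chern--Weil theory $\int\ch_k(p)$ equals, up to sign, the trace of the reduced class of $p$ in $K_k(D)\cong K_0(D)$. This extends from smooth to Lipschitz maps by smoothing.

\begin{prop}\label{prop-extension}
Given $k\geq1$, $N\geq1$ and $L>0$, there is $L'$ with the following property. Let $D$ be a scalar algebra, and let $p\colon\partial\Delta^k\to M_N(D)$ be an $L$-Lipschitz field with $\tau(p)\equiv1$. If $k\geq3$ is odd, assume that $\int_{\partial\Delta^k}\ch_{k-1}(p)=0$. Then there is $t\in\mR$ such that, for every scalar algebra $D'\supset D$ with the same unit and with $t\in K_0(D')$, the field $p$ extends to an $L'$-Lipschitz field $\Delta^k\to M_{N+2}(D')$. For $k$ even, the extension satisfies $\int_{\Delta^k}\ch_k(p)=0$.
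\end{prop}
\proof
Identify $\Delta^k$ with the unit ball by a fixed bi-Lipschitz map. All constants below depend only on $k$, $N$ and $L$.

\emph{Step 1. A first extension.} We have $[p]=[1]$ in $K_0(D)\oplus K_{k-1}(D)$. Indeed, the first components agree since $\tau(p)=1$. The reduced class vanishes for $k$ even since $K_1(D)=0$, for $k=1$ since the two values of $p$ have the same trace, and for odd $k\geq3$ by hypothesis. So there is a finite-dimensional unital subalgebra $D_0\subset D$, over which $p$ is defined, with $[p]=[1]$ in $K_0(C(\mS^{k-1},D_0))$.

Apply Lemma~\ref{lem-uniform} to each simple summand of $D_0$, and choose a unital copy of $M_n(\mC)$ in $D$ commuting with $D_0$. This gives a map $v$ into the $N\times1$ matrices over $D_0\otimes M_n(\mC)\subset D$, with bounded Lipschitz constant, such that $v^*v=1$ and $vv^*=p$. For $1/2\leq|z|\leq1$, set
$$w(z)=\begin{pmatrix}\cos\theta\cdot v(z/|z|)\\ \sin\theta\cdot1\end{pmatrix},\qquad\theta=\pi(1-|z|),\qquad p(z)=w(z)w(z)^*.$$
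On $|z|=1/2$ this is the diagonal matrix unit $e_{N+1}$, and we extend it by this constant value. If $k$ is odd, we are done.

\emph{Step 2. Cancelling the Chern integral.} Let $k$ be even, and let $c$ be the integral of $\ch_k(p)$ over the ball. Since $|\tau(px)|\leq\|x\|\,\tau(p)=\|x\|$, we have $|c|\leq C$ for a constant $C$. Fix a Bott projection $\mS^k\to M_s(\mC)$, and an integer $m>sC$. Composing with maps of degree $\pm m$ gives fields $\beta_{\pm}$ in $M_s(\mC)$ on the ball $|z|\leq1/2$, equal to a constant $\beta_0$ on its boundary, with Chern integrals $\pm m$ for the usual trace on $M_s(\mC)$.

Set $t=|c|/m$, so that $st\leq1$. If $t\in K_0(D')$, there is a $*$-homomorphism $h\colon M_s(\mC)\to M_{N+2}(D')$ which sends minimal projections to projections of trace $t$, with $h(\beta_0)\leq e_{N+1}$ and $h(1-\beta_0)\leq e_{N+2}$. On $|z|\leq1/2$, replace the constant field by
$$h(\beta_{\pm}(z))+\left(e_{N+1}-h(\beta_0)\right).$$
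This has the same boundary value, and its Lipschitz constant is at most that of $\beta_{\pm}$. It changes the Chern integral by $\pm|c|$, so one choice of sign gives zero.
\endproof

\section{Construction of the field of projections}\label{sec-field}

In this section, $X$ is zero-dimensional and has no positive coboundary. We construct an equivariant field of projections on $\fE$ which commutes with prescribed codes.

\subsection{The algebra of coefficients}

Let $G$ be the space of locally constant functions $X\to\mQ$, modulo the rational span of the coboundaries. By assumption, a non-zero function $f\geq0$ has a non-zero class in $G$, so these classes form a cone containing no line. By Zorn's lemma, this cone is contained in the positive cone of a total order on the vector space $G$. Then $G$ is a countable dimension group with order unit $[1]$.

By \cite{EHS,Elliott}, there is a unital ultramatricial algebra $B=\bigcup_nB_n$ with $K_0(B)=G$, and a unital $*$-homomorphism $\iota\colon C(X)\to\overline B$ such that $\iota(1_V)\in B$ has class $[1_V]$ for each clopen set $V$. Thus $\iota$ is injective, and
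\begin{equation}\label{eq-invariant}
\iota(\gamma e)\ \text{is equivalent to}\ \iota(e)\ \text{in}\ B,\quad\text{for all projections}\ e\in C(X)\ \text{and all}\ \gamma\in\G.
\end{equation}

For a scalar algebra $R$, let $M(R)$ be the algebra of finitely supported matrices indexed by $\G\times\mN$, with entries in the algebraic tensor product $R\otimes B$. Its completion $\overline{M(R)}$ is AF. Let $\lambda_g$ be translation of the index by $g\in\G$. For $f\in C(X)$, let $\pi(f)$ be the diagonal matrix with entry $1\otimes\iota(\gamma^{-1}f)$ at the index $(\gamma,\ell)$. These are multipliers of $\overline{M(R)}$, and $\lambda_g\pi(f)\lambda_g^*=\pi(gf)$.

Let $T\colon B\to B/[B,B]$ be the quotient by the linear span of the commutators. Extend it to $M(R)$ using the trace of $R$ and the sum of the diagonal entries. Since $B/[B,B]$ is the direct limit of the spaces $B_n/[B_n,B_n]$, an identity between values of $T$ holds if and only if it holds for every trace on $B_n$, for all large $n$. In particular, $T$ does not vanish on non-zero projections.

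\subsection{Codes on simplices}

For each color $j$, let $C_j\subset C(X)$ be the algebra spanned by some finite clopen partition. For a simplex $\sigma$ of $\fE$, define
$$C_{\sigma}=\bigcap_{(\gamma,j)\in\sigma}\gamma C_j.$$
This is the part of the code common to the vertices of $\sigma$. Note that $C_{g\sigma}=gC_{\sigma}$, and that $C_{\sigma}\subset C_{\sigma'}$ when $\sigma'$ is a face of $\sigma$.

\begin{thm}\label{thm-field}
There are integers $1\leq L_0\leq L_1\leq\cdots$, independent of the choice of the $C_j$, such that for any choice there are a scalar algebra $R$ and a projection-valued map $p\colon\fE\to M(R)$ with the following properties, for each $k$-simplex $\sigma$ and $\xi\in\sigma$:
\begin{enumerate}
\item[(a)] $p(g\xi)=\lambda_g\,p(\xi)\,\lambda_g^*$ for all $g\in\G$;
\item[(b)] $p(\xi)$ commutes with $\pi(C_{\sigma})$, and $T(\pi(e)p(\xi))=T(\iota(e))$ for all $e\in C_{\sigma}$;
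\item[(c)] $p$ is $L_k$-Lipschitz on $\sigma$.
\end{enumerate}
\end{thm}
\proof
We construct $p$ on the $k$-skeleton by induction, with values in $M(R_k)$ for scalar algebras $R_0\subset R_1\subset\cdots$, and let $R$ be their union. Let $\G_{\sigma}$ be the set of group elements occurring in the vertices of $\sigma$. We require two more properties of each $k$-simplex:
\begin{enumerate}
\item[(d)] the values of $p$ on $\sigma$ lie in a finite-dimensional subalgebra, and are supported on the indices $\G_{\sigma}\times\{1,\dots,2k+1\}$;
\item[(e)] if $k>0$ is even, then $\int_{\sigma}T\left(\pi(e)\,p\,(dp)^k\right)=0$ for all $e\in C_{\sigma}$.
\end{enumerate}
Let $R_0$ be any scalar algebra, and let $p(\gamma,j)$ be the diagonal matrix unit at the index $(\gamma,1)$. Then (b) holds by \eqref{eq-invariant}, and we take $L_0=1$.

Let $k\geq1$, and assume that $p$ is defined on the $(k-1)$-skeleton. Choose one simplex $\sigma$ in each orbit of $k$-simplices. On $\partial\sigma$, the map $p$ commutes with $\pi(C_{\sigma})$, and it is $2L_{k-1}$-Lipschitz by Lemma~\ref{lem-lipschitz}. Choose $n$ so large that:
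\begin{itemize}
\item the values of $p$ on $\partial\sigma$ have entries in $R_{k-1}\otimes B_n$;
\item for each minimal projection $e$ of $C_{\sigma}$ and each $\gamma\in\G_{\sigma}$, the projections $\iota(e)$ and $\iota(\gamma^{-1}e)$ lie in $B_n$ and are equivalent there;
\item for these $e$, the identities in (b) and (e) on the faces of $\sigma$ hold for every trace on $B_n$.
\end{itemize}
These are finitely many conditions, as the trace of a field is constant on each face.

Let $e$ be a minimal projection of $C_{\sigma}$, and $z$ a minimal central projection of $B_n$. Set $p_{e,z}=z\,\pi(e)\,p$ on $\partial\sigma$. If $z\iota(e)=0$, then $p_{e,z}=0$. Otherwise,
$$D=R_{k-1}\otimes z\iota(e)B_n\iota(e)$$
is a matrix algebra over $R_{k-1}$, and so is a scalar algebra. Consider the matrices over $R_{k-1}\otimes B_n$ supported on $\G_{\sigma}\times\{1,\dots,2k-1\}$. By the second condition on $n$, their corner cut out by $z\pi(e)$ is isomorphic to $M_N(D)$, where
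$$N=(2k-1)\,|\G_{\sigma}|\leq(2k-1)(k+1).$$
The corresponding corner for $\G_{\sigma}\times\{1,\dots,2k+1\}$ contains $M_{N+2}(D)$.

By (b), the field $p_{e,z}$ has trace $1$ in $M_N(D)$. If $k\geq3$ is odd, then by (e) its Chern integral vanishes on each face of $\sigma$, and hence on $\partial\sigma$. So Proposition~\ref{prop-extension} applies to $p_{e,z}$, and yields a number $t$. There are countably many triples $(\sigma,e,z)$, so we may choose a scalar algebra $R_k\supset R_{k-1}$ whose $K_0$-group contains all of these numbers.

Extend each $p_{e,z}$ over $\sigma$, with $R_k$ in place of $R_{k-1}$, and let $p$ be the sum of the extensions. They lie in mutually orthogonal corners. So $p$ is projection-valued, and its Lipschitz constant is the largest of theirs, which is bounded in terms of $k$ and $L_{k-1}$ alone. This defines $L_k$. The map $p$ commutes with $\pi(C_{\sigma})$ by construction. The trace identity in (b) persists by continuity, (d) is clear, and (e) holds since each summand has zero Chern integral.

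Finally, define $p$ on the other $k$-simplices by (a). This is consistent because $\G$ permutes the simplices freely, and it preserves (b) by \eqref{eq-invariant}.
\endproof

\section{AF embeddings of crossed products}\label{sec-embedding}

In this section we finish the proofs of Theorems~\ref{thm-main1} and \ref{thm-main2}. Evaluating the field $p$ on the simplicial coordinates gives an almost central projection at each scale. The segments in $\fE$ joining consecutive scales make the compressions by these projections converge.

\begin{thm}\label{thm-embedding}
Let a locally finite dimensional group $\G$ act on a zero-dimensional compact metrizable space $X$ with no positive coboundary. Then $C(X)\rtimes\G$ embeds in an AF algebra.
\end{thm}
\proof
Let $Y$ be as in Definition~\ref{def-lfd}.

\emph{Step 1. Choice of constants.} If $P,P'$ are projections with $\|P-P'\|\leq1/2$, then
$$w(P,P')=P'P\left(1-(P-P')^2\right)^{-1/2}$$
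is a partial isometry from $P$ to $P'$. The power series shows that there is a universal constant $C$ such that, for every multiplier $a$,
\begin{equation}\label{eq-commutator}
\|[w(P,P'),a]\|\leq C\max\left\{\|[P,a]\|,\|[P',a]\|\right\}.
\end{equation}
Choose finite symmetric sets $S_1\subset S_2\subset\cdots$ with union $\G$. Choose algebras $\cF_1\subset\cF_2\subset\cdots$ spanned by finite clopen partitions of $X$, which together contain every locally constant function. Let $d_n$ be the integer given by Proposition~\ref{prop-coordinates} for $S_n$. Set $k_n=d_n+d_{n+1}+1$, and choose a decreasing sequence $\e_n>0$ with
\begin{equation}\label{eq-epsilon}
8\,C\,L_{k_n}^2\,\e_n\leq2^{-n}.
\end{equation}
Let $\vp_n\colon Y\to\fE$ be given by Proposition~\ref{prop-coordinates} for $S_n$ and $\e_n$, using disjoint sets of colors for different $n$.

The map $\vp_n$ involves finitely many vertices. For each of its colors $j$, choose $C_j$ so large that $\gamma C_j\supset\cF_n$ for all vertices $(\gamma,j)$ which it involves. Set $C_j=\mC$ for unused colors. Let $R$ and $p$ be given by Theorem~\ref{thm-field}. The order of these choices is permitted because the constants $L_k$ do not depend on the $C_j$.

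\emph{Step 2. A path of almost central projections.} Set $\mathcal E=\overline{M(R)}\otimes(C(Y)\rtimes\G)$, and let $u_g$ be the canonical unitaries of $C(Y)\rtimes\G$. The formulas
$$\Pi(f\otimes h)=\pi(f)\otimes h,\qquad U_g=\lambda_g\otimes u_g$$
define a $*$-homomorphism $\Pi$ from $A'=C(X\times Y)\rtimes\G$ to the multiplier algebra of $\mathcal E$. For $n\leq t\leq n+1$, set
$$\vp_t=(n+1-t)\,\vp_n+(t-n)\,\vp_{n+1},\qquad P_t(y)=p(\vp_t(y)).$$
As the colors are disjoint, $\vp_t(y)$ lies in a simplex $\sigma$ of dimension at most $k_n$, and $C_{\sigma}\supset\cF_n$. So $P_t$ is a projection in $\overline{M(R)}\otimes C(Y)\subset\mathcal E$ which commutes with $\Pi(\cF_n\otimes C(Y))$. By (a), the value of $U_sP_tU_s^*$ at $y$ is $p(s\vp_t(s^{-1}y))$. Thus (c) and Lemma~\ref{lem-lipschitz} give, for $s\in S_n$ and $t,t'\in[n,n+1]$,
$$\|[P_t,U_s]\|\leq2L_{k_n}\e_n,\qquad\|P_t-P_{t'}\|\leq2L_{k_n}|t-t'|.$$

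Divide $[n,n+1]$ into $4L_{k_n}$ equal intervals, and let $V_n$ be the product of the partial isometries $w(P_t,P_{t'})$ for consecutive division points. Then $V_n^*V_n=P_n$ and $V_nV_n^*=P_{n+1}$. Moreover, $V_n$ commutes with $\Pi(\cF_n\otimes C(Y))$, and $\|[V_n,U_s]\|\leq2^{-n}$ for $s\in S_n$, by \eqref{eq-commutator} and \eqref{eq-epsilon}. Hence
\begin{equation}\label{eq-summable}
\sum_n\|[V_n,\Pi(a)]\|<\infty
\end{equation}
for all $a$ in a dense $*$-subalgebra of $A'$.

\emph{Step 3. The limit.} Set $W_n=V_{n-1}\cdots V_1$ for $n\geq2$, and define contractive maps $\Theta_n\colon A'\to\mathcal E$ by $\Theta_n(a)=W_n^*\Pi(a)W_n$. Then
$$\|\Theta_{n+1}(a)-\Theta_n(a)\|\leq\|[V_n,\Pi(a)]\|,$$
so by \eqref{eq-summable} the maps $\Theta_n$ converge pointwise to a $*$-preserving linear map $\Theta$. Since $W_nW_n^*=P_n$ and $\|[P_n,\Pi(a)]\|\to0$, the map $\Theta$ is a $*$-homomorphism.

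Let $V\subset X$ and $O\subset Y$ be non-empty clopen sets. For $n$ large we have $1_V\in\cF_n$, and then
$$\Theta(1_V\otimes1_O)=W_n^*\,\Pi(1_V\otimes1_O)\,P_n\,W_n.$$
This is non-zero, as $\pi(1_V)P_n(y)\neq0$ for all $y$ by (b). So $\Theta$ is injective on $C(X\times Y)$. The action on $X\times Y$ is free and $\G$ is amenable, so every non-zero ideal of $A'$ meets $C(X\times Y)$ non-trivially \cite{AS}. Therefore $\Theta$ is injective, and
$$C(X)\rtimes\G\ \subset\ A'\ \hookrightarrow\ \overline{M(R)}\otimes(C(Y)\rtimes\G).$$

As $\G$ is amenable and $Y$ is minimal, $Y$ has an invariant probability measure of full support. So $C(Y)\rtimes\G$ is separable and nuclear, has a faithful tracial state, and satisfies the UCT by \cite{Tu}. Any such algebra embeds in an AF algebra \cite{Schafhauser}; for $\G=\mZ^d$ one may also use \cite{Lin}. A tensor product of two AF algebras is AF, which proves the theorem.
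\endproof

\proof[Proof of Theorem~\ref{thm-main2}]
Assume (4), and let $Z\to X$ be the extension given by Proposition~\ref{prop-invlim}. Then $C(X)\rtimes\G$ is a subalgebra of $C(Z)\rtimes\G$, so (1) follows from Theorem~\ref{thm-embedding}.

Now let $X$ be zero-dimensional. If there is no positive coboundary, then (1) holds by Theorem~\ref{thm-embedding}, and the implications $(1)\Rightarrow(2)\Rightarrow(3)$ hold for all $C^*$-algebras. A positive coboundary is the rank function of a non-zero projection over $C(X)$ whose class in $K_0(C(X)\rtimes\G)$ is zero, and this contradicts (3).
\endproof

\proof[Proof of Theorem~\ref{thm-main1}]
Countable abelian groups are locally finite dimensional, so $(4)\Rightarrow(1)$ by Theorem~\ref{thm-main2}. The implications $(1)\Rightarrow(2)\Rightarrow(3)$ always hold, and $(3)\Rightarrow(4)$ is Theorem~\ref{thm-necessary}.
\endproof

\end{document}
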